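\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{setup}[thm]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Psef}{\operatorname{Psef}}
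\newcommand{\Null}{\operatorname{Null}}
\newcommand{\rk}{\operatorname{rk}_{\R}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title[The real rank of automorphism groups]{The real rank of automorphism groups of compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any group of automorphisms of a compact K\"ahler manifold $X$ of dimension $n$. We show that the Zariski closure of its action on the second cohomology has real rank at most $n-1$. If $n\ge3$ and equality holds, then $X$ is an equivariant modification of the quotient of a complex torus by a finite cyclic group. This extends a theorem of Campana, Wang and Zhang from minimal projective threefolds to all compact K\"ahler manifolds. It also answers the question of Dinh and Sibony on commutative groups of maximal rank, the rationally connected case included.
\end{abstract}

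\subjclass[2020]{32H50, 14J50, 32M05, 37B40}
\keywords{automorphism, entropy, real rank, complex torus}

\maketitle

\section{Introduction}

Throughout, $X$ is a connected compact K\"ahler manifold of dimension $n\ge2$. The \emph{dynamical degree} $d_p(g)$ of $g\in\Aut(X)$ is the spectral radius of $g^*$ on $H^{p,p}(X)$. By Gromov and Yomdin, the entropy of $g$ is $\max_p\log d_p(g)$. For $G\le\Aut(X)$, write $N(G)$ for the set of its elements of null entropy.

If the action of $G$ on $H^2(X,\R)$ is virtually solvable, then $G$ has a finite-index subgroup $G_1$ with $N(G_1)\lhd G_1$ and $G_1/N(G_1)\cong\Z^{r}$. The number $r$, called the \emph{dynamical rank}, is at most $n-1$. This is due to Dinh and Sibony \cite{DS} for commutative groups and to Zhang \cite{Z09} in general.

To treat arbitrary groups, let $\overline G$ be the identity component of the Zariski closure of $G$ in $\GL(H^2(X,\R))$. It is defined over $\Q$. Let $R(\overline G)$ be its solvable radical, $R(G)$ the preimage of $R(\overline G)$ in $G$, and
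$$H:=\overline G/R(\overline G).$$
The \emph{real rank} $\rk$ of an algebraic group is the dimension of a maximal $\R$-split torus, so that $\rk\overline G=\rk R(\overline G)+\rk H$.

Campana, Wang and Zhang \cite[Theorem 1.1]{CWZ} considered a minimal projective threefold and a group whose action on the N\'eron--Severi group is not virtually solvable. They proved that $R(G)$ acts there as a virtually unipotent group, and that $H(\R)$ has real rank one or is locally isomorphic to $\SL_3(\R)$ or $\SL_3(\C)$. In particular the real rank is at most $2$. Our main result makes no assumption on $X$ or on $G$.

\begin{theorem}\label{ThA}
Let $X$ be a compact K\"ahler manifold of dimension $n$, and let $G\le\Aut(X)$.
\begin{itemize}
\item[(1)] We have $\rk\overline G\le n-1$.
\item[(2)] Suppose that $n\ge3$ and $\rk\overline G=n-1$. Then there is an $\Aut(X)$-equivariant bimeromorphic morphism
$$\pi:X\to T/F,$$
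where $T$ is a complex torus and $F$ is a finite cyclic group acting freely outside a finite set. The map $\pi$ is an isomorphism over the complement of a finite set, and every automorphism of $X$ lifts to $T$.
\end{itemize}
\end{theorem}

For non-solvable groups we can say more.

\begin{theorem}\label{ThB}
Suppose that $n\ge3$ and that the action of $G\le\Aut(X)$ on $H^2(X,\R)$ is not virtually solvable.
\begin{itemize}
\item[(1)] We have $\rk H\ge1$ and $\rk R(\overline G)\le n-3$.
\item[(2)] If $\rk\overline G=n-1$, then $n=km$ with $m\ge2$ and $\rk R(\overline G)=k-1$. Moreover $H(\R)$ is locally isomorphic to a product of $k$ groups, each of which is $\SL_m(\R)$ or $\SL_m(\C)$.
\end{itemize}
\end{theorem}

In dimension three this removes minimality and projectivity from \cite[Theorem 1.1]{CWZ}, and it identifies $X$ in the case of higher rank.

\begin{corollary}\label{Cor3}
Let $X$ be a smooth compact K\"ahler threefold, and suppose that $G\le\Aut(X)$ is not virtually solvable on $H^2(X,\R)$. Then $R(G)$ is virtually unipotent on $H^2(X,\R)$, and one of the following holds.
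\begin{itemize}
\item[(1)] $H(\R)$ has real rank one.
\item[(2)] $H(\R)$ is locally isomorphic to $\SL_3(\R)$ or $\SL_3(\C)$, and $X$ is $G$-equivariantly bimeromorphic to a quotient $T/F$ as in Theorem \ref{ThA}.
\end{itemize}
The same is true for every normal projective threefold, with $\NS_\R(X)$ in place of $H^2(X,\R)$ throughout.
\end{corollary}

Dinh and Sibony \cite{DS} asked for a classification of the manifolds of dimension $n\ge3$ which carry a commutative group of dynamical rank $n-1$. Part (1) below answers this. Part (2) shows that a single automorphism may already force the same conclusion.

\begin{corollary}\label{CorDS}
Let $n\ge3$. The conclusion of Theorem \ref{ThA}(2) holds in each of the following cases.
\begin{itemize}
\item[(1)] Some subgroup of $\Aut(X)$ has dynamical rank $n-1$.
\item[(2)] For some $f\in\Aut(X)$, the numbers $d_1(f),\dots,d_{n-1}(f)$ are multiplicatively independent.
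\end{itemize}
\end{corollary}

\begin{remark}
The bounds are optimal. Let $E$ be an elliptic curve. The group $\SL_n(\Z)$ acting on $E^n$ attains the bound of Theorem \ref{ThA}(1). The group $\SL_2(\Z)\times\Z^{n-3}$ acting on $E^2\times E^{n-2}$, where $\Z^{n-3}$ is a group of units of a totally real field of degree $n-2$, attains the bound $n-3$ of Theorem \ref{ThB}(1). Theorem \ref{ThA}(2) fails for $n=2$, because there are non-Kummer $K3$ surfaces with automorphisms of positive entropy.
\end{remark}

\begin{remark}
We compare these statements with earlier work.

(1) Zhang \cite{Z16} obtained a birational form of Corollary \ref{CorDS}(1) for projective $X$ under an extra hypothesis, for instance that $X$ is not rationally connected; see also \cite{HTZ}. Zhong \cite{Zho} proved that a K\"ahler threefold with such a group is rationally connected or bimeromorphic to a torus quotient. To our knowledge the rationally connected case was open in every dimension $n\ge3$ (cf.\ the introduction of \cite{Li}). Those papers run the minimal model program, which we do not use.

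(2) Cantat and Zeghib \cite{CZ} proved the rank bound, and classified the case of equality, for lattices in almost simple Lie groups of higher rank. Our $G$ may be a free group, for example, and then it has no commutative subgroup of rank two.

(3) For $n=3$ and $G$ cyclic, Theorem \ref{ThA}(1) follows from Lo Bianco's description of the moduli of the eigenvalues \cite{LB}.

(4) The spectrum of an invariant cone, used in \S2, was introduced by Xie \cite{Xie}. For projective varieties he showed that the spectrum of the big cone consists of the ratios $d_p/d_{p-1}$, and he expressed the spectrum of the ample cone through the periodic subvarieties. The additional fact we need is Proposition \ref{kahler}: for an automorphism, passing from the big cone to the K\"ahler cone adds at most the eigenvalue $1$.
\end{remark}

Theorem \ref{ThA}(1) is proved in \S2. In the case of equality, \S3 constructs a nef and big class whose null locus can be contracted to points. The vanishing of Chern numbers against such a class is the starting point of \cite{CZ} and \cite{Z16} as well. The difficulty is that nothing is known in advance about the singularities of the contracted space. In \S4 we get around this by producing a holomorphic $1$-form, with values in a flat line bundle of finite order, on the complement of the null locus. The torus is the Albanese torus of the corresponding cyclic cover. The remaining statements are deduced in \S5.

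\section{Invariant cones and the real rank}

\begin{setup}\label{notation}{\bf Terminology and notation.}
Put $V:=H^{1,1}(X,\R)$. It contains the nef cone $\Nef$ and the pseudo-effective cone $\Psef$. These are closed salient convex cones, whose interiors are the K\"ahler cone and the big cone. Their duals in $V^*$ are denoted by $\Nef^\vee$ and $\Psef^\vee$. We use the same letter for a K\"ahler form and its class. For a K\"ahler class $\omega$, the form $\alpha\cdot\alpha'\cdot\omega^{n-2}$ on $V$ has signature $(1,\dim V-1)$. In particular, two linearly independent isotropic vectors are never orthogonal.

Fix $f\in\Aut(X)$. For $s>0$, let $E_s\subseteq V$ be the generalized eigenspace of $f^*$ for $s$, and put $E_\Sigma=\bigoplus_{s\in\Sigma}E_s$. A cohomology class has \emph{weight} $w\in\R$ if it lies in the sum of the generalized eigenspaces for the eigenvalues of modulus $e^w$. The classes of weight $w$ in $V$ form a subspace $V_w$. Weights add under cup product, so \emph{a non-zero intersection number has total weight $0$}. Let $D$ be the endomorphism of $V$ acting by $w$ on $V_w$. It is the logarithm of the hyperbolic part of $f^*$, and it is a derivation of the intersection form. Finally, put
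$$S=S(f):=\{s>0\ ;\ \gamma\circ f^*=s\gamma\text{ for some }0\ne\gamma\in\Psef^\vee\}.$$
\end{setup}

\begin{setup}\label{quoted}{\bf Results used.}
\begin{itemize}
\item[(A)] (Demailly \cite{De}.) Given a K\"ahler class $\omega$, there is $C>0$ such that $[R]+C\nu\omega$ is nef for every closed positive $(1,1)$-current $R$ whose Lelong numbers are all $\le\nu$. Every big class contains a K\"ahler current which is smooth outside a proper analytic subset.
\item[(B)] (Popovici \cite{Po}.) If $\alpha,\alpha'$ are nef and $\alpha^n>n\,\alpha^{n-1}\cdot\alpha'$, then $\alpha-\alpha'$ is big.
\item[(C)] (Demailly--P\u aun \cite{DP}.) A class $\alpha$ is nef if $\int_W\alpha\wedge\omega'^{\,p-1}\ge0$ for every irreducible subvariety $W$ of dimension $p\ge1$ and every K\"ahler class $\omega'$.
\item[(D)] (Collins--Tosatti \cite{CT}, with Boucksom \cite{Bo}.) For $L$ nef and big, let $\Null(L)$ be the union of the positive-dimensional subvarieties $W$ with $\int_WL^{\dim W}=0$. Then $L$ contains a K\"ahler current with analytic singularities whose singular set is exactly $\Null(L)$.
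\item[(E)] (Abels--Margulis--Soifer \cite{AMS}.) A Zariski-dense subgroup $\Gamma$ of a connected semi-simple real algebraic group has a finite subset $M$ with the following property: for each $g\in\Gamma$, some element of $Mg$ is $\R$-regular. An $\R$-regular element is semi-simple, and every maximal $\R$-torus containing it contains a maximal split torus.
\end{itemize}
\end{setup}

The first lemma is a form of the results of Xie \cite{Xie} on invariant cones.

\begin{lemma}\label{cone}
Let $\mathcal C$ be $\Nef$ or $\Psef$, and let $\Sigma$ be the set of eigenvalues of the eigenvectors of $f^*$ in $\mathcal C^\vee$. Then $E_\Sigma$ meets the interior of $\mathcal C$. In particular, $E_S$ contains a big class.
\end{lemma}

\begin{proof}
Otherwise the Hahn--Banach theorem shows that $\mathcal C^\vee\cap E_\Sigma^\perp$ is non-zero. This is a closed salient invariant cone, so it contains an eigenvector by the Perron--Frobenius theorem for cones. The eigenvalue belongs to $\Sigma$. But no element of $\Sigma$ is an eigenvalue on $E_\Sigma^\perp=(V/E_\Sigma)^*$.
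\end{proof}

\begin{lemma}\label{lelong}
Let $\theta$ be pseudo-effective and $\omega$ K\"ahler. There is $C>0$ such that $g^*\theta+C\omega$ is nef for all $g\in\Aut(X)$.
\end{lemma}

\begin{proof}
Take a closed positive current $R$ in $\theta$. Its Lelong numbers are bounded, and those of $g^*R$ have the same bound. Now apply (A).
\end{proof}

\begin{proposition}\label{kahler}
The space $E_{S\cup\{1\}}$ contains a K\"ahler class.
\end{proposition}

\begin{proof}
Let $0\ne\gamma\in\Nef^\vee$ be an eigenvector with eigenvalue $\lambda\notin S$. By Lemma \ref{cone}, it suffices to show that $\lambda=1$. Take a big class $\beta\in E_S$ and a K\"ahler class $\omega$ such that $\beta-\omega$ is pseudo-effective. Since $\gamma$ vanishes on $E_S$, Lemma \ref{lelong} gives
$$0\le\gamma\big((f^k)^*(\beta-\omega)+C\omega\big)=(C-\lambda^k)\,\gamma(\omega)\qquad(k\in\Z).$$
As $\gamma(\omega)>0$, we get $\lambda=1$.
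\end{proof}

\begin{proposition}\label{count}
We have $|S|\le n$, and if $|S|=n$ then $\prod_{s\in S}s=1$. If $S\ne\{1\}$, then a product of at least one and at most $n$ elements of $S\setminus\{1\}$, repetitions allowed, equals $1$.
\end{proposition}

\begin{proof}
Put $\Sigma=S\cup\{1\}$ and $\ell_t=\log t$. Take a K\"ahler class $\omega=\sum_{t\in\Sigma}\omega_t$ with $\omega_t\in E_t$. For a parameter $M\to+\infty$ and $t\in\Sigma$, set
$$k_t=\lfloor2M\ell_t\rfloor,\qquad c_t=e^{-M\ell_t^2},\qquad\Omega_t=c_t\,(f^{k_t})^*\omega,\qquad\Omega=\sum_{t\in\Sigma}\Omega_t .$$
The classes $\Omega_t$ are K\"ahler. Along a subsequence, $\Omega_t\cdot\Omega^{n-1}/\Omega^n$ tends to some $\tau_t\ge0$, and $\sum\tau_t=1$.

Let $s\in S$, and let $\gamma\in\Psef^\vee$ be an eigenvector for $s$. Up to bounded factors, $\gamma(\Omega_t)$ equals $\exp(M\ell_s^2-M(\ell_s-\ell_t)^2)$. Hence $\gamma(\Omega_s)/\gamma(\Omega)\to1$. By (B), the class $n(\Omega_s\cdot\Omega^{n-1}/\Omega^n)\,\Omega-\Omega_s$ is pseudo-effective. Applying $\gamma$ gives $\tau_s\ge1/n$. Thus $|S|\le n$.

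Next, we have
$$D\Omega_t-\ell_t\Omega_t=\sum_{u\ne t}(\ell_u-\ell_t)\,c_u(f^{k_u})^*v_{t,u},\qquad v_{t,u}:=\frac{c_t}{c_u}(f^{k_t-k_u})^*\omega_u .$$
The norm of $v_{t,u}$ is at most a polynomial in $M$ times $e^{-M(\ell_t-\ell_u)^2}$. So the classes $o(1)\omega\pm v_{t,u}$ are nef, and therefore so are the classes $o(1)\Omega\pm(D\Omega_t-\ell_t\Omega_t)$. The identity $D\Omega\cdot\Omega^{n-1}=0$ now yields $\sum\tau_t\ell_t=0$. If $|S|=n$, then $\tau_s=1/n$ for all $s\in S$, which proves the second assertion.

Suppose that $S\ne\{1\}$. Replacing $f$ by $f^{-1}$ if necessary, we may assume that $s:=\max S>1$. Note that $\omega_s\neq0$, since $\gamma(\omega)>0$ for $\gamma$ as above. After normalization, the classes $(f^k)^*\omega$ converge to a non-zero nef class $\alpha\in E_s$. Expanding $\alpha\cdot\omega^{n-1}>0$, we find a non-zero intersection number $\alpha\cdot\omega_{t_1}\cdots\omega_{t_{n-1}}$. Then $st_1\cdots t_{n-1}=1$.
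\end{proof}

\begin{lemma}\label{generic}
Let $b\ge1$. There are $f\in G$, acting through $\overline G$, and a maximal $\R$-torus of $\overline G$ containing the semi-simple part $f_s$ of $f^*$, with the following properties. The split part $A$ of this torus has dimension $\rk\overline G$. Moreover, if $\chi$ runs over the characters of the torus on $V\otimes\C$, and if the $a_\chi$ are integers with $\sum|a_\chi|\le b$, then
$$\sum a_\chi\log|\chi(f_s)|=0\quad\Longrightarrow\quad\sum a_\chi\,\chi|_A=0 .$$
\end{lemma}

\begin{proof}
We may assume that $G$ maps into $\overline G$. On a maximal torus, consider the product of the functions $\psi-1$, where $\psi$ runs over the non-trivial characters of the form $\sum a_\chi\chi$ with $\sum|a_\chi|\le2b$. This product is non-zero and invariant under the Weyl group of the reductive quotient of $\overline G$. So it extends to a non-zero regular class function $\Delta$ on $\overline G$.

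Apply (E) to the image of $G$ in $H$, and lift the resulting finite set to $M\subset G$. By Zariski density there is $g\in G$ such that $\Delta$ does not vanish on $Mg$. Choose $f\in Mg$ whose image in $H$ is $\R$-regular, and take any maximal $\R$-torus of $\overline G$ containing $f_s$. Its image in $H$ contains a maximal split torus, and it contains a maximal torus of $R(\overline G)$. Hence $\dim A=\rk\overline G$.

Given a relation as in the statement, the character $\psi=\sum a_\chi(\chi+\bar\chi)$ takes the value $1$ at $f_s$. Since $\Delta(f_s)\neq0$, it is trivial. As $\bar\chi=\chi$ on $A$, the lemma follows.
\end{proof}

We say that $f$ is of \emph{maximal type} if $S(f)$ consists of $n$ numbers $\mu_i=e^{\ell_i}$ and, for $a\in\Z^n$ with all $|a_i|\le2n$,
\begin{equation}\label{star}
a\cdot\ell:=\sum a_i\ell_i=0\quad\Longleftrightarrow\quad a\in\Z\one,\qquad\text{where }\one=(1,\dots,1).
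\end{equation}

\begin{setup}\label{pfA1}{\bf Proof of Theorem \ref{ThA}(1).}
We prove in addition that \emph{if $\rk\overline G=n-1$, then $G$ contains an element of maximal type.}

Take $f$ and $A$ from Lemma \ref{generic}, with $b=2n^2$. Then $A$ acts on each non-zero $V_w$ through a single character, and it acts trivially on $V_0$. For $s\in S':=S\setminus\{1\}$, let $\chi_s$ be the character of $A$ on $V_{\log s}$.

By Proposition \ref{kahler}, the common kernel of the $\chi_s$ fixes a K\"ahler class. Now $\overline G$ preserves the Hodge decomposition and the intersection form. So the stabilizer of a K\"ahler class in $\overline G(\R)$ preserves the Hodge--Riemann scalar product on $H^2(X,\R)$, and is compact. Hence the $\chi_s$ span the character group of $A$ over $\Q$.

If $S'=\emptyset$, then $A$ is trivial. Otherwise Proposition \ref{count} and Lemma \ref{generic} give a non-trivial linear relation among the $\chi_s$. Therefore
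$$\rk\overline G=\dim A\le|S'|-1\le n-1 .$$
In the case of equality, $S=S'$ has $n$ elements and their product is $1$. Thus $\sum\chi_s=0$, and up to scalars this is the only relation among the $\chi_s$. By Lemma \ref{generic}, \eqref{star} holds. \qed
\end{setup}

\section{Automorphisms of maximal type}

In \S3 and \S4 we assume that $n\ge3$ and that $f$ is of maximal type. We may replace $f$ by a positive power at any time; this multiplies all the $\ell_i$ by the same integer. ``Periodic'' means $f$-periodic.

Let $\ee_1,\dots,\ee_n$ be the standard basis of $\Z^n$. For $r\in\N^n$, put $|r|=\sum r_i$. By \eqref{star}, we have $r\cdot\ell\ne0$ whenever $0<|r|<n$. In particular $\mu_i\ne1$. Using Lemma \ref{cone} and Proposition \ref{kahler}, we fix
\begin{itemize}
\item eigenvectors $\gamma_i\in\Psef^\vee$ with eigenvalues $\mu_i$;
\item a big class $\beta=\beta_1+\dots+\beta_n$ with $\beta_i\in E_{\mu_i}$;
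\item a K\"ahler class $\omega=\omega_0+\omega_1+\dots+\omega_n$ with $\omega_0\in E_1$ and $\omega_i\in E_{\mu_i}$.
\end{itemize}
Note that $\gamma_i(\beta_i)=\gamma_i(\beta)>0$, and likewise $\gamma_i(\omega_i)>0$.

\begin{lemma}\label{monomials}
\begin{itemize}
\item[(1)] $V_{\ell_i}=\R\beta_i$. In particular $f^*\beta_i=\mu_i\beta_i$.
\item[(2)] Let $\beta^r=\prod\beta_i^{r_i}$. If $|r|=n$, then $\beta^r=0$ unless $r=\one$. If $|r|=n-1$, then $\beta^r=0$ unless $r=\one-\ee_j$ for some $j$.
\item[(3)] As linear forms on $V$, we have $\gamma_j(\beta_j)\,\beta^{\one-\ee_j}=(\beta_1\cdots\beta_n)\,\gamma_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $q(\alpha,\alpha')=\alpha\cdot\alpha'\cdot\omega^{n-2}$. If $\alpha\in V_w$, $\alpha'\in V_{w'}$ and $q(\alpha,\alpha')\ne0$, then expanding $\omega^{n-2}$ gives
$$w+w'+r'\cdot\ell=0\quad\text{for some }r'\in\N^n\text{ with }|r'|\le n-2 .$$
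A vector $2\ee_i+r'$ cannot lie in $\Z\one$. So $V_{\ell_i}$ is totally isotropic for $q$, which proves (1).

The first claim of (2) follows from \eqref{star}. Let $|r|=n-1$ and $\beta^r\ne0$. There is $\alpha\in V_w$, where $w=-r\cdot\ell$, such that $\alpha\cdot\beta^r\ne0$. Choose $j$ with $r_j=0$.

If $q(\alpha,\alpha)\ne0$, then $r'-2r=t\one$ for some $r'$ as above and some $t\in\Z$. Summing the coordinates gives $t=-1$, whence $r'_j=-1$, which is absurd. So $\alpha$ is isotropic. If $q(\alpha,\beta_j)\ne0$, then $r'+\ee_j-r=t\one$. This time $t=0$, and again $r'_j=-1$. So $\alpha$ and $\beta_j$ are isotropic and orthogonal, hence proportional. Therefore $w=\ell_j$, that is, $r+\ee_j=\one$.

Both sides of (3) vanish on $V_w$ for $w\ne\ell_j$, and they agree on $\beta_j$.
\end{proof}

\begin{lemma}\label{periodic}
Let $W\subsetneq X$ be a periodic irreducible subvariety. Then $\varphi^*\beta_i=0$ for all $i$ and every holomorphic map $\varphi$ from a compact K\"ahler manifold into $W$.
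\end{lemma}

\begin{proof}
We may assume that $p:=\dim W\ge1$. Pullback by a surjective map of compact K\"ahler manifolds is injective on cohomology. Using a resolved fibre product, we may therefore assume that $\varphi$ is a resolution of $W$.

Suppose that $\varphi^*\beta_i\ne0$ for some $i$ with $\mu_i>1$, and take the largest such $\mu_i$. The nef classes $\mu_i^{-k}\varphi^*(f^k)^*\omega$ converge to $\varphi^*\omega_i$ as $k\to+\infty$. So $\varphi^*\omega_i$ is nef and non-zero. Since $\varphi^*\omega$ is nef and big, we get $\int_W\omega_i\wedge\omega^{p-1}>0$. The class of $W$ has weight $0$, so $r\cdot\ell=0$ for some $r$ with $0<|r|\le p<n$. This is impossible. For $\mu_i<1$, argue with $f^{-1}$.
\end{proof}

\begin{lemma}\label{nef}
There are $x_i>0$ such that $\sum x_i'\beta_i$ is nef whenever $1/2\le x_i'/x_i\le2$ for all $i$.
\end{lemma}

\begin{proof}
By (A), $\beta$ contains a K\"ahler current which is smooth outside a proper analytic subset $B$. The decreasing sequence $\bigcap_{k=0}^{m}f^{-k}(B)$ is constant from some index $m$ on. Its final value $B_0$ is $f$-invariant. Hence $B_0=\bigcap_{k\in I}f^{-k}(B)$ for every set $I$ of $m+1$ consecutive integers.

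Put $x_i=e^{M\ell_i^2}$, with $M$ large. We check (C). Given $W$ and $\omega'$, let $c_i=\int_W\beta_i\wedge\omega'^{\,p-1}$. If $W\subseteq B_0$, then all the $c_i$ vanish by Lemma \ref{periodic}. Otherwise each $I$ contains some $k$ with $W\not\subseteq f^{-k}(B)$. Restricting the pullback of our current by $f^k$ to $W$, we obtain
\begin{equation}\label{window}
\textstyle\sum_i c_i\mu_i^k>0\quad\text{for some }k\in I .
\end{equation}

Let $c=\max_i|c_i|x_i$. Suppose that $c_jx_j\le-c/4n$ for some $j$. For $i\neq j$ and $|k-2M\ell_j|\le m+1$, we have
$$\frac{|c_i|\mu_i^k}{|c_j|\mu_j^k}\le4n\,\frac{x_j}{x_i}\,e^{k(\ell_i-\ell_j)}=e^{-M(\ell_i-\ell_j)^2+O(1)} .$$
The $O(1)$ does not depend on $M$, $W$ or $\omega'$. So for $M$ large the ratio is less than $1/n$, which contradicts \eqref{window}. Hence $c_jx_j>-c/4n$ for all $j$, and $c_ix_i=c$ for some $i$. It follows that $\sum c_ix_i'\ge c/2-(n-1)c/2n>0$.
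\end{proof}

From now on we put
$$L:=\sum x_i\beta_i,\qquad Z:=\Null(L),\qquad U:=X\setminus Z .$$
For small $\delta>0$ the class $L-\delta\beta$ is nef. Hence $L$ is nef and big, and $\beta_1\cdots\beta_n>0$. By Lemma \ref{monomials},
\begin{equation}\label{Ln}
L^{n-1}=\sum y_j\gamma_j\quad\text{with all }y_j>0 .
\end{equation}
The classes $CL-(f^{\pm1})^*L$ are nef for $C$ large, so $Z$ is $f$-invariant. By Lemma \ref{periodic}, \emph{$Z$ is the union of the periodic proper subvarieties of positive dimension}. Using (D), we fix a K\"ahler current $\Xi\in L$ with analytic singularities and with singular set $Z$.

\begin{lemma}\label{contract}
There are a neighbourhood $N_0$ of $Z$ and a smooth function $\rho$ on $N_0\setminus Z$ such that $\rho\to-\infty$ along $Z$ and $\ddb\rho\ge c\,\omega$ for some $c>0$. There is a bimeromorphic morphism $\pi:X\to Y$ onto a normal compact complex space, which maps $Z$ to a finite set and is an isomorphism on $U$.
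\end{lemma}

\begin{proof}
Resolve the singularities of $\Xi$ by a modification $\nu:X_1\to X$ which is an isomorphism over $U$. Then $\nu^*L$ is the sum of a K\"ahler class and an effective $\R$-divisor $P$, whose support is the normal crossing divisor $\nu^{-1}(Z)$. By Lemma \ref{periodic}, the class $-P$ is K\"ahler on each component of $P$. After perturbing and scaling $P$, we may assume that it is integral.

Then $\OO(-P)$ is ample on $\nu^{-1}(Z)$, so it has a smooth metric whose curvature is positive near $\nu^{-1}(Z)$. Put $\rho=\log|s_P|^2$, where $s_P$ is the canonical section of $\OO(P)$. The sublevel sets of $\rho$ give strongly pseudoconvex neighbourhoods of $Z$, in which $Z$ is the maximal compact analytic subset. Grauert's criterion \cite{Gr} now gives $\pi$.
\end{proof}

Subtracting a constant from $\rho$, we may assume that $N:=Z\cup\{\rho\le0\}$ is compact with smooth boundary $\{\rho=0\}$. If $Z$ is empty, so is $N$. We will use the following two standard facts several times.

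\begin{lemma}\label{tools}
\begin{itemize}
\item[(1)] If $v$ is plurisubharmonic near $\{a\le\rho\le0\}$, then $v\le\max_{\partial N}v$ on this set.
\item[(2)] Let $R$ be a closed positive $(1,1)$-current which is smooth on $U$, whose potentials tend to $-\infty$ along $Z$, and whose class is nef. For $K\subset U$ compact and $\varepsilon>0$, the class $[R]+\varepsilon\omega$ contains a K\"ahler form equal to $R+\varepsilon\omega$ on $K$.
\item[(3)] For $R$ as in $(2)$, we have $\int_UR^n\le[R]^n$. For every closed positive $(1,1)$-current $\Theta$ on $X$, we have $\int_U\Theta\wedge\Xi^{n-1}\le[\Theta]\cdot L^{n-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $\delta>0$, and suppose that $v+\delta\rho$ attains its maximum on $\{a\le\rho\le0\}$ at a point $y$ with $\rho(y)<0$. The zero set of the Levi polynomial of $\rho$ at $y$ contains a germ of curve through $y$ which lies in $\{\rho\ge\rho(y)\}$. On this curve $v+\delta\rho$ is strictly subharmonic, a contradiction. Now let $\delta\to0$.

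(2) Write $R=\theta+\ddb\phi$ with $\theta$ smooth. Choose a smooth $\psi$ with $\theta+\varepsilon\omega+\ddb\psi>0$, and take the regularized maximum of $\phi$ and $\psi-C$ for $C$ large.

(3) Apply (2) to $R$ and to $\Xi$, let $\varepsilon\to0$, and let $K$ exhaust $U$.
\end{proof}

\section{Twisted one-forms and quotients of tori}

For a unitary local system $\VV$ on $U$, let $\Omega(\VV)$ be the space of holomorphic $1$-forms on $U$ with values in $\VV$. We impose no growth condition along $Z$.

\begin{lemma}\label{semistable}
Every coherent subsheaf $\FF\subseteq\Omega^1_X$ satisfies $c_1(\FF)\cdot L^{n-1}\le0$. Moreover,
$$c_1(X)\cdot L^{n-1}=c_1(X)^2\cdot L^{n-2}=c_2(X)\cdot L^{n-2}=0 .$$
\end{lemma}

\begin{proof}
Let $r=\rank\FF$. A fixed Hermitian metric on $\Omega^r_X$ induces a singular metric on $\det\FF$ whose curvature is at most $C\omega$. Thus $C\omega-c_1(\FF)$ is pseudo-effective, with $C$ independent of $\FF$. Applying this to $(f^k)^*\FF$, we get $\mu_j^k\gamma_j(c_1(\FF))\le C\gamma_j(\omega)$ for all $k\in\Z$. Hence $\gamma_j(c_1(\FF))\le0$, and we conclude by \eqref{Ln}.

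The Chern classes of $X$ have weight $0$. For $0<p<n$, the class $L^p$ is a sum of classes of non-zero weight. This gives the equalities, since $n\ge3$.
\end{proof}

Jinnouchi \cite{Ji} has recently proved a general flatness theorem for polystable bundles which attain equality in the Bogomolov--Gieseker inequality for a nef and big class. The next proposition is a weak statement of the same kind. Since $Z$ is contractible, it can be deduced directly from the following results on a holomorphic vector bundle over a compact K\"ahler manifold. Here $F_h$ is the curvature of a Hermitian metric $h$.
\begin{itemize}
\item[(F)] (Jacob \cite{Ja}.) Up to normalizing constants, $\inf_h\|\Lambda F_h\|^2_{L^2}$ is the sum of the squares of the Harder--Narasimhan slopes, divided by the volume.
\item[(G)] Along Donaldson's heat flow $(h_t)$, the norm $\|F_{h_t}\|_{L^2}$ does not increase. If $\|F_{h_0}\|_{L^2}$ is small enough, then $|F_{h_1}|\le C\|F_{h_0}\|_{L^2}$ on the half of any given ball. The threshold and $C$ depend only on the rank and on the geometry of that ball. This is the small energy regularity theorem \cite{HT}, whose proof is local, combined with the Bochner and mean value inequalities.
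\end{itemize}

\begin{proposition}\label{exist}
There is an irreducible unitary local system $\VV$ on $U$ with $\Omega(\VV)\ne0$.
\end{proposition}

\begin{proof}
Let $\varepsilon$ run through a sequence tending to $0$. By Lemma \ref{tools}(2), there are K\"ahler forms $\omega_\varepsilon\in L+\varepsilon\omega$ which equal $\Xi+\varepsilon\omega$ on compact sets exhausting $U$.

For $\FF\subseteq\Omega^1_X$ we have $c_1(\FF)\cdot L^{n-1}\le0$, and $C\omega-c_1(\FF)$ is pseudo-effective. So $c_1(\FF)\cdot\omega_\varepsilon^{n-1}\le C'\varepsilon$, with $C'$ independent of $\FF$. Also $c_1(X)\cdot\omega_\varepsilon^{n-1}=O(\varepsilon)$. Hence all the Harder--Narasimhan slopes of $T_X$ with respect to $\omega_\varepsilon$ are $O(\varepsilon)$, while the volume is at least $L^n>0$. By the Chern--Weil formula, $\|F_h\|_{L^2}^2-\|\Lambda F_h\|_{L^2}^2$ is a constant multiple of $(2c_2(X)-c_1(X)^2)\cdot\omega_\varepsilon^{n-2}$. This tends to $0$ by Lemma \ref{semistable}. So (F) gives metrics on $T_X$ whose curvature tends to $0$ in $L^2(\omega_\varepsilon)$. By (G), we obtain metrics $h_\varepsilon$ on $T_X$ whose curvature tends to $0$ locally uniformly on $U$.

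Fix a smooth metric $h$ on $T_X$, and let $u_\varepsilon$ be the logarithm of the squared norm of the identity map $(T_X,h)\to(T_X,h_\varepsilon)$. Scale $h_\varepsilon$ so that the maximum of $u_\varepsilon$ on the compact set $\overline{X\setminus N}\subset U$ is $0$. There is a constant $C$, depending only on $h$, such that $\ddb u_\varepsilon\ge-C\omega$ on any given compact subset of $U$ once $\varepsilon$ is small. Applying Lemma \ref{tools}(1) to $u_\varepsilon+(C/c)\rho$, we see that the $u_\varepsilon$ are locally uniformly bounded above on $U$.

Take a locally finite cover of $U$ by small balls. On each ball there are holomorphic frames of $T_X$ in which the matrix of $h_\varepsilon$ tends uniformly to the identity. Indeed, in Uhlenbeck's gauge \cite{Uh} the connection matrices tend to $0$ in $W^{1,p}$ for every finite $p$, so the unitary frames can be corrected to holomorphic ones by matrices tending to the identity. Along a subsequence, the transition matrices converge to holomorphic unitary matrices. These are locally constant, and they define a unitary local system $\WW$.

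Now write the identity map using fixed holomorphic frames on the source and the new frames on the target. The resulting holomorphic matrices are locally uniformly bounded. By Montel's theorem, a subsequence converges to a holomorphic map $T_U\to\WW\otimes\OO_U$. This map is non-zero by our scaling. Thus $\Omega(\WW)\ne0$, and we take a suitable irreducible summand of $\WW$.
\end{proof}

\begin{lemma}\label{bound}
Let $\VV$ run over the isomorphism classes of irreducible unitary local systems on $U$. The evaluation map $\bigoplus_\VV\VV^\vee\otimes\Omega(\VV)\to\Omega^1_U$ is generically injective. In particular, $\sum_\VV\rank\VV\cdot\dim\Omega(\VV)\le n$.
\end{lemma}

\begin{proof}
By Schur's lemma, it suffices to prove the following. If $\WW$ is a unitary local system and $\phi:\WW\otimes\OO_U\to\Omega^1_U$ has generic rank $r>0$, then the kernel of $\phi$ is generically a local subsystem of $\WW$.

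The sheaf $\pi_*\Omega^r_X$ is coherent, and meromorphic functions extend across the points of the normal space $Y$. Hence the saturation of the image of $\phi$ extends to a saturated subsheaf $\FF\subseteq\Omega^1_X$. Then $\sigma=\Lambda^r\phi$ is a section of $\det\FF\otimes\Lambda^r\WW^\vee$ over $U$. Give $\det\FF$ a smooth metric with curvature $\theta\in2\pi c_1(\FF)$, and put $v=\log|\sigma|^2$. We have $\theta+\ddb v\ge0$ on $U$.

For $C$ large, $v+C\rho$ is plurisubharmonic near $N\setminus Z$. It is bounded above by Lemma \ref{tools}(1), so it extends across $Z$, as does $\rho$. Therefore, on $X$, the current $\theta+\ddb v$ is the sum of a closed positive current $\Theta$ and a real combination of divisors contained in $Z$. These divisors have zero intersection with $L^{n-1}$. So $[\Theta]\cdot L^{n-1}\le0$ by Lemma \ref{semistable}, and $\Theta=0$ on $U$ by Lemma \ref{tools}(3).

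Let $\sigma_a$ be the components of $\sigma$ in a flat orthonormal frame. We have shown that $\log\sum|\sigma_a|^2$ is pluriharmonic. So the point $[\sigma_a]$ of projective space is locally constant. This point determines the kernel of $\phi$.
\end{proof}

For $\eta\in\Omega(\VV)$ with components $\eta_a$ in a local flat orthonormal frame, put $\Theta_\eta=i\sum\eta_a\wedge\bar\eta_a$. This is a semi-positive $(1,1)$-form on $U$. The next lemma is a twisted version of an extension theorem of van Straten and Steenbrink \cite{SS}.

\begin{lemma}\label{closed}
Every $\eta\in\Omega(\VV)$ is closed, and $\int_U\Theta_\eta\wedge\omega^{n-1}<\infty$.
\end{lemma}

\begin{proof}
Put $\Theta=\Theta_\eta$, $\Phi=\sum\eta_a\wedge\overline{\partial\eta_a}$ and $\Psi=\sum\partial\eta_a\wedge\overline{\partial\eta_a}$. The form $\Psi$ is positive, and $\Psi=d\Phi=\ddb\Theta$.

Take a smooth convex function $\psi$ which is constant on $(-\infty,-1]$, equals $t$ for $t\ge1$, and has $\psi',\psi''>0$ on $[-\frac12,\frac12]$. For $k\ge2$, put $\rho_k=\psi(\rho+k)-k$ and $\kappa_k=\ddb\rho_k$. Then $\rho_k\le0$ on $N$, and $\rho_k=\rho$ near $\partial N$. The form
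$$\kappa_k=\psi'\,\ddb\rho+\psi''\,i\partial\rho\wedge\bar\partial\rho$$
is semi-positive and vanishes near $Z$. Since $n\ge3$, the form $\kappa_k^{n-2}$ also vanishes near $Z$. Stokes' formula gives
$$\int_N\Psi\wedge\kappa_k^{n-2}=C_1,\qquad\int_N\Theta\wedge\kappa_k^{n-1}=C_2+\int_N\rho_k\,\Psi\wedge\kappa_k^{n-2}\le C_2,$$
where $C_1$ and $C_2$ are integrals over $\partial N$ which do not depend on $k$. As $\ddb\rho\ge c\,\omega$, it follows that $\Psi\wedge\omega^{n-2}$ and $\Theta\wedge\omega^{n-1}$ are integrable on $U$. It also follows that, for the shells $N_k=\{|\rho+k|\le\frac12\}$,
$$\sup_k\int_{N_k}\Theta\wedge i\partial\rho\wedge\bar\partial\rho\wedge\omega^{n-2}<\infty .$$

Take a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,-\frac12]$ and $\chi=1$ on $[\frac12,\infty)$. Let $\chi_k=\chi(\rho+k)$, extended by $1$ outside $N$. By Stokes' formula and the Cauchy--Schwarz inequality for $(2,0)$-forms,
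$$\int_U\chi_k\Psi\wedge\omega^{n-2}=\Big|\int_U\partial\chi_k\wedge\Phi\wedge\omega^{n-2}\Big|\le C\Big(\int_{N_k}\Psi\wedge\omega^{n-2}\Big)^{1/2}.$$
The right-hand side tends to $0$. Hence $\Psi\wedge\omega^{n-2}=0$, which means that $\partial\eta=0$.
\end{proof}

By Lemma \ref{bound}, only finitely many irreducible $\VV$ have $\Omega(\VV)\ne0$, and $f$ permutes them. After replacing $f$ by a power, we can choose a flat isometry $f^*\VV\cong\VV$ for each of them. Then $f^*$ acts on the finite-dimensional space $\Omega(\VV)$. The moduli of its eigenvalues do not depend on the choice of the isometry.

\begin{proposition}\label{eigen}
Let $\VV$ be irreducible with $\Omega(\VV)\ne0$. Every eigenvalue $\lambda$ of $f^*$ on $\Omega(\VV)$ satisfies $|\lambda|^2\in S$. Moreover, $\VV$ has rank one and finite order.
\end{proposition}

\begin{proof}
Let $\eta$ be an eigenvector for $\lambda$. By Lemma \ref{closed} and the Skoda--El Mir theorem, the extension of $\Theta_\eta$ by zero is a closed positive current $\Theta$ on $X$. It satisfies $f^*\Theta=|\lambda|^2\Theta$. By Lemma \ref{tools}(3), we have $[\Theta]\cdot L^{n-1}>0$. So \eqref{Ln} shows that $|\lambda|^2=\mu_j$ for some $j$, and then $[\Theta]\in\R\beta_j$.

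By Lemma \ref{lelong}, the class $\mu_j^k[\Theta]+C\omega$ is nef for all $k\in\Z$. Hence $[\Theta]$ is nef. Lemma \ref{tools}(3) gives
$$\int_U(\Xi+t\Theta)^n\le(L+t[\Theta])^n\qquad(t\ge0).$$
By Lemma \ref{monomials}(2), the right-hand side has degree at most one in $t$. Thus $\Theta^2\wedge\Xi^{n-2}=0$ on $U$, and $\Theta_\eta$ has rank at most one at every point. By Lemma \ref{bound}, its generic rank is $\rank\VV$. So $\rank\VV=1$.

The classes of the prime divisors contained in $Z$ are linearly independent. Indeed, a relation among them would give a pluriharmonic function on $U$ with logarithmic poles along $Z$, which Lemma \ref{tools}(1) forbids. Hence $H^1(U,\R)=H^1(X,\R)$. The first assertion, applied to the trivial local system, shows that $1$ is not an eigenvalue of $f^*$ on this space. So the cokernel of $f_*-1$ on the finitely generated group $H_1(U,\Z)$ is finite. The character of $\VV$ factors through this cokernel.
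\end{proof}

\begin{setup}\label{pfA2}{\bf Proof of Theorem \ref{ThA}(2).}
By \ref{pfA1}, the group $G$ contains an element $f$ of maximal type. We keep the notation above.

\smallskip
\emph{Step 1: a cover with $n$ holomorphic one-forms.}
Take $\VV$ from Proposition \ref{exist}. It has rank one and finite order $m$. Let $U'\to U$ be the associated \'etale cover, whose group $F$ is cyclic of order $m$. The map $f$ lifts to an automorphism of $U'$ commuting with $F$, which we still call $f$.

By the theorem of Grauert and Remmert, $U'\to U$ extends to finite covers of $X$ and of $Y$ by normal spaces. Let $Y'$ be the cover of $Y$. Let $X'$ be an $f$-equivariant K\"ahler resolution of the cover of $X$ which does not modify $U'$. Then $X'\to Y'$ contracts $Z':=X'\setminus U'$ to a finite set.

On an isolated singularity of dimension $n$, holomorphic $p$-forms on the smooth locus extend to any resolution if $p\le n-2$ (see \cite{SS}). Hence
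$$H^0(X',\Omega^1_{X'})=H^0(U',\Omega^1_{U'})=\bigoplus_{k=0}^{m-1}\Omega(\VV^{\otimes k}).$$
This space is non-zero, and it has dimension at most $n$ by Lemma \ref{bound}. By Proposition \ref{eigen}, each eigenvalue $\lambda$ of $f^*$ on it has $|\lambda|^2\in S$. The product of the numbers $|\lambda|^2$ is $1$, because $f^*$ is an automorphism of the lattice $H^1(X',\Z)$. By \eqref{star}, each $\mu_j$ occurs exactly once. So $H^0(X',\Omega^1_{X'})$ has a basis $\eta_1,\dots,\eta_n$ of common eigenvectors of $f^*$ and $F$, where $\eta_j$ has weight $\ell_j/2$.

\smallskip
\emph{Step 2: the torus.}
Let $a:X'\to T_0$ be the Albanese map. It is $f$-equivariant, and $\dim T_0=n$. The torus $T_0$ has no periodic subvariety $W$ of dimension $p$ with $0<p<n$. Indeed, we would have $\int_W(\sum i\eta_j\wedge\bar\eta_j)^p>0$, whereas every term of the expansion has non-zero weight. Consequently $a$ is surjective, and $a(Z')$ is finite.

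The components of the ramification divisor of $a$ are periodic. Their images in $X$ lie in $Z$, so $a$ is \'etale on $U'$. Thus $a$ induces a finite map $Y'\to T_0$ which is \'etale outside a finite set. Since $Y'$ is normal and punctured balls are simply connected, this map is \'etale. Therefore $T:=Y'$ is a complex torus, and $Y=T/F$. The group $F$ acts freely on $U'$, whose complement is finite.

\smallskip
\emph{Step 3: $\Aut(X)$ preserves $Z$.}
The space $Y$ is $\Q$-factorial, so the exceptional locus $Z$ of $\pi$ is a divisor. Let $Z_j$ be its components. We have
\begin{equation}\label{decomp}
H^2(X,\R)=H^2(T,\R)^F\oplus\bigoplus_j\R[Z_j].
\end{equation}
The weights on $H^{1,1}(T)$ are among the numbers $(\ell_a+\ell_b)/2$, and these are non-zero by \eqref{star}. Hence $V_0=\bigoplus\R[Z_j]$. The class $\beta_j$ is a positive multiple of that of $i\eta_j\wedge\bar\eta_j$, so $L$ comes from a K\"ahler class on $T$. It follows that $V_0$ is the kernel of the form $q_L(\alpha,\alpha')=\alpha\cdot\alpha'\cdot L^{n-2}$ on $V$.

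Let $\mathfrak g$ be the Lie algebra of the Zariski closure of $\Aut(X)$ in $\GL(V)$. It contains $D$, so it is spanned by elements $u$ with $[D,u]=wu$ and $w\in\R$. We claim that $uV_0\subseteq V_0$ for each such $u$.

Otherwise $w$ is a non-zero weight of $V$, say $w=(\ell_a+\ell_b)/2$. If $u\beta_j\ne0$, then $\ell_j+w$ is also a weight of $V$. By \eqref{star}, one of the vectors
$$2\ee_j+\ee_a+\ee_b-\ee_c-\ee_d,\qquad2\ee_j+\ee_a+\ee_b$$
then lies in $\Z\one$, for some $c$ and $d$. The first has coordinate sum $2$. The second has coordinate sum $4$ and a coordinate at least $2$. Both cases are impossible for $n\ge3$. Hence $uL=0$. So $u$ is skew for $q_L$ and preserves its kernel $V_0$. This proves the claim.

Therefore a normal subgroup $G^0$ of finite index in $\Aut(X)$ preserves $V_0$. For $g\in G^0$ we get $g(Z_j)\cdot L^{n-1}=0$, so that $g(Z)=Z$. For an arbitrary $g\in\Aut(X)$, the divisor $g(Z)$ is then $G^0$-invariant. Its components are thus periodic, and again $g(Z)=Z$. Hence $\Aut(X)$ acts on $Y$, and $\pi$ is equivariant.

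\smallskip
\emph{Step 4: lifting.}
This step is classical (cf.\ \cite[\S3]{Be}). Dividing $T$ by the translations contained in $F$, we may assume that $F$ contains no non-trivial translation. The universal cover of $U$ is the complement of a discrete set in $\C^n$, and its deck group $\Gamma$ is a crystallographic group. By Hartogs' theorem, every automorphism of $U$ lifts to an automorphism of $\C^n$ normalizing $\Gamma$. The lattice of $T$ is the translation subgroup of $\Gamma$, which is characteristic. So the lift descends to $T$. \qed
\end{setup}

\section{Non-solvable groups and applications}

\begin{setup}\label{pfB}{\bf Proof of Theorem \ref{ThB}.}
We may replace $G$ by a finite-index subgroup. The inequality $\rk H\ge1$ is obtained as in \cite[\S4]{CWZ}. The image of $G$ in $H(\R)$ is Zariski-dense and lies in an arithmetic subgroup. If $H(\R)$ were compact, this image would be finite. Then $H$ would be trivial, contrary to the assumption.

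If $\rk\overline G\le n-2$, it follows that $\rk R(\overline G)\le n-3$. If $\rk\overline G=n-1$, the same bound follows from (2), because $k=1$ for $n=3$, and $k-1\le n/2-1\le n-3$ for $n\ge4$. It remains to prove (2). We use the notation of \ref{pfA2}.

Lift $G$ to $T$, and let $\hat G$ be the identity component of the Zariski closure of the lifts in $\GL(H^1(T,\R))$. This is a $\Q$-group, and $\hat G(\R)$ acts faithfully on $H^{1,0}(T)=\bigoplus\C\eta_j$. By \eqref{decomp}, $\hat G$ maps onto $\overline G$. The kernel fixes a K\"ahler class of $T$, so it is compact. Hence $\rk\hat G=n-1$.

A maximal split torus of $\hat G$ containing the hyperbolic part of $f^*$ preserves each line $\C\eta_j$. By counting dimensions, its Lie algebra $\mathfrak a$ consists of all the real diagonal matrices of trace zero.

Let $\Lambda\subseteq H^1(T,\Q)$ be an irreducible $\hat G$-submodule over $\Q$. Let $a_j\le2$ be the dimension of the part of weight $\ell_j/2$ in $\Lambda\otimes\R$. The determinant of $f^*$ on $\Lambda$ is $\pm1$, so $\sum a_j\ell_j=0$. By \eqref{star}, all the $a_j$ are positive. Therefore the projection $\Lambda\otimes\C\to H^{1,0}(T)$ is surjective. Now $\Lambda\otimes\C$ is a direct sum of Galois conjugate irreducible modules. So $H^{1,0}(T)$ is a direct sum of $k$ irreducible modules of the same dimension $m$, and $\hat G$ is reductive. Each summand is spanned by some of the $\eta_j$.

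The Lie algebra $\hat{\mathfrak g}$ of $\hat G(\R)$ is the sum of its diagonal part and of the root spaces $\hat{\mathfrak g}\cap\C e_{ij}$, where the $e_{ij}$ are the elementary matrices with $i\ne j$. Write $i\sim j$ if $i=j$ or $\hat{\mathfrak g}\cap\C e_{ij}\ne0$. This relation is transitive, as one sees by taking brackets. It is symmetric because $\hat G$ is reductive. Its classes correspond to the $k$ irreducible summands.

Thus the restricted root system of $\hat{\mathfrak g}$ is a sum of $k$ copies of $A_{m-1}$, with multiplicities at most $2$. Every compact ideal commutes with $\mathfrak a$, so it is diagonal and abelian. Consequently $[\hat{\mathfrak g},\hat{\mathfrak g}]$ is a sum of $k$ algebras isomorphic to $\mathfrak{sl}_m(\R)$ or $\mathfrak{sl}_m(\C)$, and it is the Lie algebra of $H(\R)$. Since $H$ is non-trivial, $m\ge2$. Finally,
$$\rk R(\overline G)=n-1-k(m-1)=k-1. \eqno\qed$$
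\end{setup}

\begin{setup}{\bf Proof of Corollary \ref{Cor3}.}
By Theorem \ref{ThB}(1), the quotient of $R(\overline G)$ by its unipotent radical is a compact torus. The image of $R(G)$ in this torus lies in an arithmetic subgroup, so it is finite. Thus $R(G)$ is virtually unipotent on $H^2(X,\R)$. Theorems \ref{ThA} and \ref{ThB} show that $\rk H$ is $1$ or $2$, and that (2) holds if it is $2$.

If $X$ is a normal projective threefold, apply this to a $G$-equivariant resolution $\tilde X$. The space $\NS_\R(X)$ is an invariant rational subspace of $H^2(\tilde X,\R)$. Hence the radical and the semi-simple group attached to $\NS_\R(X)$ are quotients of those attached to $H^2(\tilde X,\R)$. The semi-simple quotient has positive real rank, by the argument at the beginning of \ref{pfB}. The assertions follow. \qed
\end{setup}

\begin{setup}{\bf Proof of Corollary \ref{CorDS}.}
By Theorem \ref{ThA}, it suffices to find a group $G$ with $\rk\overline G\ge n-1$.

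(1) Let $G$ have dynamical rank $n-1$. We may assume that $G$ maps into the connected solvable group $\overline G$, which is triangular on $H^2(X,\C)$. The logarithms of the moduli of the diagonal entries define a homomorphism from $G$ to a real vector space of dimension $\rk\overline G$. Its kernel is $N(G)$. Its image is discrete, because only finitely many monic integral polynomials of a given degree have all their roots in a given disc. Hence $n-1\le\rk\overline G$.

(2) Take $G=\langle f\rangle$. The group $\overline G$ contains the Zariski closure of the group generated by the hyperbolic part of $f^*$. This closure is a split torus, whose dimension is the rank of the multiplicative group generated by the moduli of the eigenvalues of $f^*$ on $H^2(X,\C)$. Each $d_p(f)$ is the exponential growth rate of $(f^k)^*\omega^p\cdot\omega^{n-p}$ for a K\"ahler class $\omega$, so it is a product of $p$ such moduli. The rank is therefore at least $n-1$. \qed
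\end{setup}

\end{document}
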